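\documentclass[letterpaper,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\Sort}{\mathrm{Sort}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{Sorting and Selection in a Fixed Number of Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study deterministic algorithms that submit their comparisons in $k$ batches, or rounds. For every
fixed $k$, we show that sorting $n$ keys takes $\Theta(n^{1+1/k}(\log n)^{1-1/k})$ comparisons in the
worst case, and that finding the median takes $\Theta(n^{1+\gamma}(\log n)^{1-\gamma})$ comparisons,
where $\gamma=1/(2^k-1)$. We also show that the best single round of $M$ comparisons leaves
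$\Theta(\min\{n^2,n^3\log n/M\})$ pairs unresolved, for $M$ up to a constant fraction of $n^2$.
These results close gaps left by Pippenger, by Alon and Azar, and by Bollob\'as and Brightwell in
1987--88. They improve the upper bounds for all $k\ge2$ and the lower bounds for all $k\ge3$. The
schemes are built from sorting subsequences, applied to several
partitions of the keys at once. The converse follows from an adversary that maintains three mutually
incomparable groups of keys.
\end{abstract}

\section{Introduction}

\IEEEPARstart{C}{omparisons} are the standard means of learning an unknown ranking, and the number
required depends on how much feedback is available between them. With full feedback, sorting takes
$\Theta(n\log n)$ comparisons and selection takes $\Theta(n)$. With none, both take $\Theta(n^2)$.
Valiant's parallel model \cite{Val} lies in between: comparisons are submitted in rounds, and each
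round may depend on the outcomes of the earlier ones. The model also describes rankings obtained from
human judges, where a new round is much more expensive than a new comparison \cite{BMW}.

For a fixed number of rounds, the correct powers of $n$ were found in the 1980s. To our knowledge,
the order of growth for deterministic algorithms has remained open in each of the following three
problems (see \cite{GGK} for a survey of the first).

\textbf{Sorting in rounds:} H\"aggkvist and Hell \cite{HH} showed that $k$ rounds require
$\Omega(n^{1+1/k})$ comparisons, and randomized algorithms attain this order \cite{AAV}. For
deterministic algorithms, $O(n^{1+1/k}\log n)$ comparisons suffice \cite{BT,BH}, as do
$O(n^{1+1/k}(\log n)^{2-2/k})$ \cite{Pip}. For two rounds the best bound is
$O(n^{3/2}\log n/\sqrt{\log\log n})$ \cite{AAV,Bol}. Alon and Azar \cite{AA} proved the lower bound
$\Omega(n^{1+1/k}(\log n)^{1/k})$ for $k\ge2$.

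\textbf{Selection in rounds:} Let $\gamma=1/(2^k-1)$ with $k\ge2$. Pippenger \cite{Pip} selects a key
of any given rank with $O(n^{1+\gamma}(\log n)^{2-2\gamma})$ comparisons. The median requires
$\Omega(n^{1+\gamma}(\log n)^{2\gamma})$ \cite{AA}.

\textbf{Approximate sorting in one round:} Rabin asked how many simultaneous comparisons are needed to
determine the order of all but $o(n^2)$ pairs. The number must grow faster than $n\log n$
\cite{AA,BB}. Bollob\'as and Brightwell \cite{BB} showed that a random set of comparisons succeeds
exactly when its size grows faster than $n\log n\log\log n/\log\log\log n$.

We determine the answer to all three problems. Table~\ref{tab} compares the bounds for the first two.
For the third, any number of comparisons that grows faster than $n\log n$ is enough.

\begin{table}[h]
\centering
\caption{Logarithmic factors in the number of comparisons, with $L=\log n$ and $\gamma=1/(2^k-1)$.}
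\label{tab}
\begin{tabular}{l|c|ccc}
Problem & Power of $n$ & Earlier lower bound & Earlier upper bound & Exact order\\ \hline
Sorting, $k=2$ & $n^{3/2}$ & $L^{1/2}$ & $L/\sqrt{\log L}$ & $L^{1/2}$\\
Sorting, $k\ge3$ & $n^{1+1/k}$ & $L^{1/k}$ & $L$ & $L^{1-1/k}$\\
Median, $k\ge2$ & $n^{1+\gamma}$ & $L^{2\gamma}$ & $L^{2-2\gamma}$ & $L^{1-\gamma}$\\ \hline
\end{tabular}
\end{table}

Wang, Mazumdar and Wornell \cite{WMW} treat approximate sorting
as lossy compression of a permutation, and show that sorting disjoint subsequences is a quantizer of
optimal rate. Their bounds count bits and do not address rounds. Our way of choosing comparisons
resembles this operation. A single partition into subsequences reveals nothing about keys in different
parts, so we sort the parts of several partitions in the same round. This quickly places every key
below, and above, a moderately large set of others. Independent random comparisons then link these
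sets. The cost of the two stages is a sum of two logarithms, where the earlier schemes based on random
graphs pay nearly their product.

\begin{remark}[Ideas taken from earlier work]
Narrowing the possible ranks in one round and then recursing is the method of \cite{Pip}. Our
construction of large sets with no edges between them follows the arguments of \cite{KST,BE}. We also
use a degeneracy bound on operator norms, as in \cite{Hay}, and a short greedy certificate in a union
bound, in the spirit of \cite{KW}. Sorting subsequences one partition after another is the mechanism
of Shellsort, for which an $O(n\log n)$ average was obtained recently \cite{DW}. No result of these
papers is assumed in our proofs.
\end{remark}

Section~\ref{sec:form} defines the problems, and Section~\ref{sec:rel} relates two ways to measure
what a round leaves unknown. The trade-offs are stated in Section~\ref{sec:trade}, and the schemes that
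achieve them are given in Section~\ref{sec:schemes}. Section~\ref{sec:conc} lists some remaining
questions. The detailed proofs are in the appendices.

\section{Problem formulation}\label{sec:form}

\subsection{Notation and facts}

We write $[a:b]=\{a,a+1,\dots,b\}$. There are $n$ keys, and a \emph{ranking} assigns them the distinct
ranks $1,\dots,n$. The median is the key of rank $\lceil n/2\rceil$. For a real function $f$ on a
finite set, $\|f\|$ is its Euclidean norm. We use Hoeffding's inequality in the form
\begin{equation}\label{eq:hoef}
\PP[\mathrm{Bin}(z,1/2)<z/4]\le e^{-z/8}.
\end{equation}

\subsection{Measures of uncertainty}

A round of comparisons is a graph $G$ on the keys. Given a ranking, we write $x\prec y$, and say that
$x$ is \emph{known to be below} $y$, if $G$ has a path from $x$ to $y$ along which the ranks increase.
These are the relations implied by the outcomes of the round.

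\begin{definition}[Unresolved pairs]
A pair of distinct keys $x,y$ is \emph{unresolved} if neither $x\prec y$ nor $y\prec x$.
\end{definition}

\begin{definition}[Candidates]
The \emph{rank interval} of a key $x$ is
\[
I(x)=\bigl[\,1+|\{y:y\prec x\}|\;:\;n-|\{y:x\prec y\}|\,\bigr].
\]
The key is a \emph{candidate} for rank $R$ if $R\in I(x)$.
\end{definition}

The interval $I(x)$ can be computed from the outcomes, and it contains the true rank of $x$.

\begin{example}
Name four keys by their ranks, and compare $\{1,2\}$, $\{2,4\}$ and $\{3,4\}$. Then $1\prec4$ by
transitivity. The unresolved pairs are $\{1,3\}$ and $\{2,3\}$, and the candidates for rank $2$ are the
keys $1$, $2$ and $3$.
\end{example}

\subsection{Comparison problems}

Algorithms are deterministic, and only comparisons are counted.

\begin{definition}[Cost in $k$ rounds]
$\Sort_k(n)$ is the least worst-case total number of comparisons with which the ranking can be found
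in $k$ rounds. $\Sel_k(n,R)$ is the same quantity for finding the key of rank $R$, and
$\Sel_k(n)=\max_R\Sel_k(n,R)$.
\end{definition}

\begin{definition}[Uncertainty after one round]
$U(n,M)$ is the minimum, over graphs with at most $M$ edges, of the maximum, over rankings, of the
number of unresolved pairs.
\end{definition}

The schemes rely on a guarantee that holds within every subset of the keys.

\begin{definition}[Resolving graph]
Let $\Delta$ be a positive integer. A graph is \emph{$\Delta$-resolving} if, for every ranking, every
set $A$ of keys contains at most $\Delta|A|$ unresolved pairs.
\end{definition}

\section{Relationships between measures of uncertainty}\label{sec:rel}

The interval $I(x)$ has one more element than there are unresolved pairs containing $x$. The total
number of unresolved pairs therefore controls the number of candidates for an average rank. A resolving
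graph gives this control at every rank.

\begin{theorem}\label{thm:cand}
After a round on a $\Delta$-resolving graph, every rank has at most $21\Delta$ candidates.
\end{theorem}

\begin{IEEEproof}
Fix $R$, put $R_0=R-2\Delta-1$, and let $A$ be the set of candidates for $R$ whose true rank is at most
$R_0$. Suppose that $|A|\ge6\Delta+3$. The number of resolved pairs in $A$ is then at least
\[
|A|\left(\frac{|A|-1}{2}-\Delta\right)\ge|A|(2\Delta+1).
\]
Hence some $u\in A$ is known to be below all members of a set $X\subset A$ of size $2\Delta+1$.

Let $Y$ be the set of keys $y$ of rank above $R_0$ for which $u\prec y$ fails. By transitivity, every
pair in $X\times Y$ is unresolved. If $|Y|\ge2\Delta+1$, some set of $4\Delta+2$ keys would contain
$(2\Delta+1)^2>\Delta(4\Delta+2)$ unresolved pairs. So $|Y|\le2\Delta$, and $u$ is known to be below at
least $n-R_0-2\Delta=n-R+1$ keys. This contradicts $R\in I(u)$.

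Thus $|A|\le6\Delta+2$, and at most $8\Delta+2$ candidates have rank below $R$. The same holds above
$R$ by symmetry, which gives a total of $16\Delta+5\le21\Delta$.
\end{IEEEproof}

\section{Trade-offs between comparisons and rounds}\label{sec:trade}

\subsection{One round}

\begin{theorem}[Sparse resolving graphs]\label{thm:graph}
There is an absolute constant $C$ such that, for all integers $n\ge2$ and $1\le\Delta\le n$, some
$\Delta$-resolving graph on $n$ keys has at most $Cn^2\ln n/\Delta$ edges.
\end{theorem}

The graph is constructed in Sections~\ref{sec:blocks} and~\ref{sec:link}. The next result shows that
its size is optimal in order, except near the ends of the range of $\Delta$.

\begin{theorem}[Approximate sorting]\label{thm:one}
There is an absolute constant $c_0>0$ such that, as $n\to\infty$, uniformly for $1\le M\le c_0n^2$,
\[
U(n,M)=\Theta\left(\min\left\{n^2,\ \frac{n^3\log n}{M}\right\}\right).
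\]
In particular, $U(n,M)=o(n^2)$ if and only if $M/(n\log n)\to\infty$.
\end{theorem}

The proof is in Appendix~\ref{app:one}.

\begin{remark}[Kendall tau distortion]\label{rem:kt}
Any ranking consistent with the outcomes disagrees with the true one only on unresolved pairs. Thus $M$
nonadaptive comparisons form a source code, in the sense of \cite{WMW}, with worst-case Kendall tau
distortion $O(n^3\log n/M)$. Appendix~\ref{app:one} shows that no $M$ nonadaptive comparisons do better
in order when $n^{3/2}\le M\le c_0n^2$.
\end{remark}

\subsection{Several rounds}

\begin{theorem}[Sorting and selection]\label{thm:main}
For every fixed $k\ge2$,
\[
\Sort_k(n)=\Theta\bigl(n^{1+1/k}(\log n)^{1-1/k}\bigr).
\]
With $\gamma=1/(2^k-1)$, both $\Sel_k(n)$ and $\Sel_k(n,\lceil n/2\rceil)$ are
\[
\Theta\bigl(n^{1+\gamma}(\log n)^{1-\gamma}\bigr).
\]
The implied constants depend only on $k$.
\end{theorem}

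\begin{IEEEproof}[Proof sketch]
Achievability follows from Theorems~\ref{thm:cand} and~\ref{thm:graph} by the recursions in
Sections~\ref{sec:sort} and~\ref{sec:sel}. For the converse, a graph of density $\rho$ contains three
sets of size about $\rho^{-1}\log n$ with no edges between them (Appendix~\ref{app:geom}). The
adversary gives the keys of such a triple adjacent ranks. It must answer the comparisons inside each
set, but it leaves the relative position of the three sets open. In the next round it aligns them where
few comparisons were made, and finds a new triple there. A factor $\log n$ is thereby gained in every
round but the last. The full proof is in Appendix~\ref{app:main}.
\end{IEEEproof}

\section{Comparison schemes}\label{sec:schemes}

Fix $n$ and $\Delta$ as in Theorem~\ref{thm:graph}. Let $Q$ be the largest positive integer with
$9Q\ln Q\le\Delta$, and let $Q_0$ be a sufficiently large absolute constant. If $Q<Q_0$, then $\Delta$
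is bounded and the complete graph satisfies the theorem. Otherwise put
\begin{equation}\label{eq:par}
D=\left\lceil\frac{768\ln n}{\ln Q}\right\rceil,\qquad p=\frac DQ,\qquad m=Q^{3/4},\qquad
r=\lfloor\ln Q\rfloor .
\end{equation}
Since $Q\le n$ and $Q\ln Q=\Theta(\Delta)$, we have $p=\Theta(\ln n/\Delta)$. If $p\ge1$ the complete
graph again suffices, so we assume $p<1$. Our graph is the union of two graphs $G_1$ and $G_2$, each
with at most $pn^2$ edges.

\subsection{Sorting subsequences of several partitions}\label{sec:blocks}

Let $h_1,\dots,h_D$ be maps from the keys to $[1:Q]$. Each map partitions the keys into at most $Q$
\emph{blocks}. The graph $G_1$ joins two keys whenever some $h_i$ puts them in the same block, so it
sorts every block.

\begin{lemma}\label{lem:hash}
The maps can be chosen so that $G_1$ has at most $pn^2$ edges and every set $W$ of at most $2m$ keys
satisfies
\begin{equation}\label{eq:sparse}
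\sum_{i=1}^D\bigl(|W|-|h_i(W)|\bigr)\le\frac{D|W|}{32}.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:hash}. We fix such maps from now on.

Consider a set $A$ of $N$ keys with any order on it, and name its keys $1,\dots,N$ in increasing order.
Let $\pi_i(x)$ be the next larger key of $A$ in the $h_i$-block of $x$. If there is none, put
$\pi_i(x)=N+1$, and let $\pi_i(N+1)=N+1$. The \emph{upward walk} from $u$ starts at $X_0=u$ and applies
an independent, uniformly chosen $\pi_i$ at each step. We write $\PP_u$ for its law and define
\[
a(u)=\min\{a:\PP_u[X_r\le a]\ge1/2\},\qquad
\mu_u(x)=\PP_u[X_r=x]\,\mathbf 1\{x\le a(u)\}\quad(x\in[1:N]).
\]
If $\mu_u(x)>0$, then $u\prec x$. If $a(u)\le N$, then $\mu_u$ has total mass at least $1/2$. Reversing
the order gives a downward walk from $v$, absorbed at $0$, a threshold $b(v)\in[0:v]$, and weights
$\nu_v$ supported on keys $y\ge b(v)$ with $y\prec v$.

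On average the walks do not travel far, and their endpoints are well spread.

\begin{lemma}\label{lem:walk}
For every ordered set of $N$ keys and all $u,x\in[1:N]$,
\[
\sum_{u'}\mu_{u'}(x)\le1,\qquad \sum_{u'}\bigl(a(u')-u'\bigr)\le2rQN,\qquad \|\mu_u\|\le5m^{-1/2}.
\]
The same bounds hold for the weights $\nu_v$ and the distances $v-b(v)$.
\end{lemma}

The proof is in Appendix~\ref{app:walk}.

\subsection{Linking by random comparisons}\label{sec:link}

Call a pair $u<v$ in $A$ \emph{separated} if $a(u)<b(v)$. Its \emph{rectangle} is
$\operatorname{supp}\mu_u\times\operatorname{supp}\nu_v$. If a pair $(x,y)$ in the rectangle is
compared, then $u\prec x\prec y\prec v$. We call a separated pair \emph{unlinked} if its rectangle
contains no edge of $G_2$.

\begin{lemma}\label{lem:link}
There is a graph $G_2$ with at most $pn^2$ edges such that, for every $N$, every ordered set of $N$
keys has at most $NQ\ln Q$ unlinked pairs.
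\end{lemma}

The proof is in Appendix~\ref{app:link}.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:graph}]
Take $G=G_1\cup G_2$, any ranking, and any set $A$ of $N$ keys. An unresolved pair $u<v$ in $A$ is
either unlinked or not separated. In the second case
\[
v-u\le\bigl(a(u)-u\bigr)+\bigl(v-b(v)\bigr),
\]
so $v-u\le2(a(u)-u)$ or $v-u\le2(v-b(v))$. By Lemma~\ref{lem:walk} there are at most $8rQN$ such pairs.
With Lemma~\ref{lem:link}, the set $A$ contains at most $9NQ\ln Q\le\Delta N$ unresolved pairs. The
graph has at most $2pn^2=O(n^2\ln n/\Delta)$ edges.
\end{IEEEproof}

\subsection{Sorting in $k$ rounds}\label{sec:sort}

In the first round, use the graph of Theorem~\ref{thm:graph}. For $0\le j<\lceil n/\Delta\rceil$, let
\[
J_j=[\,j\Delta+1:\min\{(j+1)\Delta+1,\,n\}\,],\qquad B_j=\{x:I(x)\cap J_j\ne\emptyset\}.
\]
A key in $B_j$ either has its true rank in $J_j$ or is a candidate for an endpoint of $J_j$.
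Theorem~\ref{thm:cand} gives $|B_j|\le\Delta+1+42\Delta\le44\Delta$. Sort all the sets $B_j$ in
parallel in the remaining $k-1$ rounds. Any two keys of consecutive ranks lie in a common $B_j$, so the
ranking is then determined. Therefore
\begin{equation}\label{eq:recsort}
\Sort_k(n)\le\frac{Cn^2\ln n}{\Delta}+\Bigl\lceil\frac n\Delta\Bigr\rceil
\max_{n'\le44\Delta}\Sort_{k-1}(n').
\end{equation}

\subsection{Selection in $k$ rounds}\label{sec:sel}

Use the same first round. A key that is not a candidate for rank $R$ has its whole interval on one side
of $R$. The rank of the target among the candidates is thus known, and
\begin{equation}\label{eq:recsel}
\Sel_k(n)\le\frac{Cn^2\ln n}{\Delta}+\max_{n'\le21\Delta}\Sel_{k-1}(n').
\end{equation}

\section{Concluding Remarks}\label{sec:conc}

We have found the order of the deterministic cost of sorting and of median selection in any fixed
number of rounds, and the order of the uncertainty left by a single round. For sorting, the advantage
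of randomization is exactly a factor of order $(\log n)^{1-1/k}$. By the result of \cite{BB},
Theorem~\ref{thm:one} also shows that independent random comparisons are not an optimal design for one
round, and that adding sorted blocks makes them optimal.

Our graphs are obtained by the probabilistic method, and we have not tried to make the constants small.
The explicit constructions of \cite{WZ} are within a factor $n^{o(1)}$ of optimal, and it would be
interesting to reach the exact order explicitly. We also leave open the case in which $k$ grows with
$n$.

\appendices

\section{Geometry of sparse comparison graphs}\label{app:geom}

Given three disjoint vertex sets, we call an edge a \emph{cross} edge if it joins two different sets,
and an \emph{inner} edge if it lies within one set.

\begin{lemma}\label{lem:hole}
Let $X_1,X_2,X_3$ be disjoint sets of $\ell$ vertices each, with at most $\rho\ell^2$ cross edges and
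at most $d\ell$ inner edges, where $\rho>0$ and $d\ge1$. Let $\lambda\ge1$, and let $s$ be an integer
with
\begin{equation}\label{eq:hole}
5\lambda\le s\le\min\left\{\frac{\lambda}{1024\rho},\ \frac{2^{-\lambda}\ell}{128}\right\}.
\end{equation}
Put $\chi=\lceil1152\cdot2^\lambda ds/\ell\rceil$. Then there are at least $\ell/(4s)$ pairwise
disjoint triples $(A_1,A_2,A_3)$ such that $A_i\subset X_i$, $|A_i|=s$, each $A_i$ can be properly
colored with $\chi$ colors, and no edge joins $A_i$ to $A_j$ for $i\ne j$.
\end{lemma}

\begin{IEEEproof}
At most $\ell/4$ vertices meet more than $8\rho\ell$ cross edges, and at most $\ell/4$ meet more than
$8d$ inner edges. Delete these vertices. The remainder $Z_i$ of $X_i$ has at least $\ell/2$ vertices
and a proper coloring with at most $8d+1\le9d$ colors. We remove triples one at a time. Until
$\ell/(4s)$ triples have been removed, each $Z_i$ still has at least $\ell/4$ vertices, so it is enough
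to find one triple under this condition. We use two operations.

\emph{Choosing.} Any $Z'\subset Z_i$ with $|Z'|\ge2^{-\lambda}\ell/8$ contains a $\chi$-colorable set
of size $16s$. Indeed, its $\chi$ largest color classes hold at least
$\min\{1,\chi/(9d)\}|Z'|\ge16s$ vertices.

\emph{Thinning.} Suppose we are given one or two disjoint subsets of $\bigcup_{i\ne j}Z_i$, each of
size between $4s$ and $16s$. We claim that they can be shrunk, each to at least a quarter of its size,
so that at least $2^{-\lambda}\ell/8$ vertices of $Z_j$ have no neighbor in what remains. The average
number of neighbors that a vertex of $Z_j$ has in the given sets is at most
\[
\frac{32s\cdot8\rho\ell}{\ell/4}=1024\rho s\le\lambda .
\]
Keep each vertex of the given sets independently with probability $1/2$. By Jensen's inequality, the
expected fraction of $Z_j$ with no kept neighbor is at least $2^{-\lambda}$. By \eqref{eq:hoef}, the
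probability that some set keeps less than a quarter of its vertices is at most
$2e^{-s/2}\le2^{-\lambda-1}$. So for some outcome no set shrinks too much and the fraction is at least
$2^{-\lambda-1}$. This proves the claim.

Now choose $F_1\subset Z_1$ of size $16s$. Thin it against $Z_2$, and choose $F_2$ of size $16s$ among
the vertices of $Z_2$ with no neighbor in $F_1$. Thin $F_1$ and $F_2$ against $Z_3$, and choose $F_3$
among the vertices of $Z_3$ with no neighbor in either. The three sets have sizes at least $s$, $4s$
and $16s$. Take $A_i$ to be any $s$ vertices of $F_i$.
\end{IEEEproof}

\section{Proofs on the comparison schemes}

\subsection{Proof of Lemma~\ref{lem:hash}}\label{app:hash}

Choose all values $h_i(x)$ independently and uniformly. The expected number of edges of $G_1$ is at
most $pn^2/2$, so the edge bound fails with probability at most $1/2$.

Fix $W$ of size $w\le2m$, and reveal the $Dw$ values on $W$ one at a time. The left side of
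\eqref{eq:sparse} counts the values that repeat an earlier value of the same map. Each value is a
repeat with conditional probability at most $2m/Q=2Q^{-1/4}$. For $Q\ge Q_0$, inequality
\eqref{eq:sparse} therefore fails with probability at most
\[
2^{Dw}\bigl(2Q^{-1/4}\bigr)^{Dw/32}=\bigl(2^{33}Q^{-1/4}\bigr)^{Dw/32}\le Q^{-Dw/256}\le n^{-3w}.
\]
The sum over all nonempty $W$ is at most $\sum_{w\ge1}n^{-2w}\le1/3$. Hence both properties hold with
positive probability. \hfill\IEEEQED

\subsection{Proof of Lemma~\ref{lem:walk}}\label{app:walk}

By symmetry it is enough to treat the upward walk. For a function $f$ on $[1:N]$, define
\[
(Tf)(y)=\frac1D\sum_{i=1}^D\ \sum_{x:\,\pi_i(x)=y}f(x),\qquad y\in[1:N].
\]
The law of $X_j$, restricted to $[1:N]$, is $T^j\delta_u$. Each $y\le N$ has at most one preimage under
each $\pi_i$. It follows that $T$ does not increase the $\ell_1$, $\ell_2$ or $\ell_\infty$ norm.

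\subsubsection{Total weight}
Applying $T^j$ to the constant function $1$ gives
\begin{equation}\label{eq:load}
\sum_u\PP_u[X_j=x]\le1\qquad(j\ge0,\ x\in[1:N]).
\end{equation}
This implies the first bound.

\subsubsection{Distance traveled}
Fix $c\in[1:N]$. Each block of $h_i$ has at most one key $x$ with $x\le c<\pi_i(x)$. By
\eqref{eq:load},
\[
\sum_{u\le c}\PP_u[X_r>c]=\sum_{j<r}\sum_u\PP_u[X_j\le c<X_{j+1}]\le rQ .
\]
If $u\le c<a(u)$, then $\PP_u[X_r>c]>1/2$. There are thus at most $2rQ$ such keys $u$. Summing over $c$
gives the second bound.

\subsubsection{Spread}
Form a directed multigraph on $[1:N]$ with an arc $(x,\pi_i(x))$ for every $x$ and $i$ such that
$\pi_i(x)\le N$. All in-degrees and out-degrees are at most $D$. The arcs coming from one block form a
path. So the number of arcs inside a set $W$ is at most the left side of \eqref{eq:sparse}. In
particular, every nonempty set of at most $2m$ keys has a key that meets at most $D/16$ of the arcs
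inside the set.

Let $f,g\ge0$ each have support of size at most $m$, and let $W$ be the union of the supports.
Repeatedly remove from $W$ a key that meets at most $D/16$ of the remaining arcs, and charge those arcs
to it. By the Cauchy--Schwarz inequality, the arcs $(x,y)$ charged to their tails satisfy
\[
\sum f(x)g(y)\le\Bigl(\frac D{16}\|f\|^2\Bigr)^{1/2}\bigl(D\|g\|^2\bigr)^{1/2}=\frac D4\|f\|\|g\| .
\]
The same holds for the arcs charged to their heads. Hence
\begin{equation}\label{eq:contract}
\langle Tf,g\rangle\le\tfrac12\|f\|\|g\| .
\end{equation}

Now let $f\ge0$ be any function of total mass at most $1$. Put $S=\{f>1/m\}$ and $S'=\{Tf>1/m\}$. Both
sets have fewer than $m$ elements. The part of $f$ outside $S$ and the part of $Tf$ outside $S'$ each
have norm at most $m^{-1/2}$. By \eqref{eq:contract},
\[
\|Tf\|\le\|\mathbf 1_{S'}T(\mathbf 1_Sf)\|+2m^{-1/2}\le\tfrac12\|f\|+2m^{-1/2}.
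\]
Iterating gives $\|\mu_u\|\le\|T^r\delta_u\|\le2^{-r}+4m^{-1/2}$. Finally, $2^{-r}\le m^{-1/2}$ by
\eqref{eq:par} for $Q\ge Q_0$. \hfill\IEEEQED

\subsection{Proof of Lemma~\ref{lem:link}}\label{app:link}

Include each pair of keys in $G_2$ independently with probability $p$. The edge bound fails with
probability at most $1/2$.

Fix an ordered set of $N$ keys. Its rectangles depend only on this ordered set and on the maps $h_i$.
All their elements $(x,y)$ have $x<y$, so distinct elements are distinct potential edges. For a
separated pair, put $\omega_{uv}(x,y)=\mu_u(x)\nu_v(y)$. Separation implies $a(u)\le N$ and
$b(v)\ge1$. By Lemma~\ref{lem:walk},
\begin{equation}\label{eq:omega}
\sum_{x,y}\omega_{uv}(x,y)\ge\frac14,\qquad\|\omega_{uv}\|\le\frac{25}m,\qquad
\sum_{u,v}\omega_{uv}(x,y)\le1 .
\end{equation}

Let $z=6N\ln n/p$, and suppose that there are more than $8z$ unlinked pairs. Start with $E=\emptyset$.
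As long as some unlinked pair has $\omega_{uv}$-mass at least $1/8$ outside $E$, add its rectangle to
$E$. By the Cauchy--Schwarz inequality and the second bound in \eqref{eq:omega}, each step adds at
least $(m/200)^2$ elements. When the process stops, every unlinked pair has mass at least $1/8$ inside
$E$. The third bound in \eqref{eq:omega} then gives $|E|\ge z$.

We have shown that, for some $j\ge1$, there are $j$ rectangles whose union contains no edge of $G_2$
and has at least
\[
\max\left\{z,\ \frac{jm^2}{40000}\right\}\ge\frac z2+\frac{jm^2}{80000}
\]
elements. There are at most $n^{2j}$ choices of $j$ rectangles. Also
$pm^2\ge768\sqrt Q\ln n/\ln Q\ge240000\ln n$ for $Q\ge Q_0$. The probability of more than $8z$ unlinked
pairs is therefore at most
\[
e^{-pz/2}\sum_{j\ge1}n^{2j}e^{-jpm^2/80000}\le n^{-3N}\sum_{j\ge1}n^{-j}\le n^{-3N}.
\]
There are at most $n^N$ ordered sets of size $N$, and $\sum_{N\ge1}n^{-2N}\le1/3$. So with positive
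probability the edge bound holds and no ordered set has more than $8z$ unlinked pairs. By
\eqref{eq:par}, $8z\le NQ\ln Q$. \hfill\IEEEQED

\section{Proofs on the trade-offs}

\subsection{Proof of Theorem~\ref{thm:one}}\label{app:one}

\subsubsection{Achievability}
If $M\ge Cn\ln n$, apply Theorem~\ref{thm:graph} with $\Delta=\lceil Cn^2\ln n/M\rceil$. At most
$n\Delta$ pairs are unresolved. For smaller $M$ the bound $n^2$ is trivial.

\subsubsection{Converse for $M\le n^{3/2}$}
Bounds of this kind go back to \cite{AA,BB}; we give a short proof for completeness. Let $d=4M/n$. At
most $n/2$ keys have degree above $d$, and we give them the highest ranks. Rank the other $N\ge n/2$
keys uniformly at random. An increasing path between two of these $N$ keys uses no other keys. Put
\[
z=\min\left\{\lfloor N/2\rfloor,\ \left\lfloor\frac{(N-1)\ln n}{4d}\right\rfloor\right\}.
\]
Among the $N$ keys there are at most $Nd^j$ directed paths with $j$ edges. For $j\le z$, such a path is
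increasing, with end ranks at most $z$ apart, with probability at most
\[
\frac{\binom zj}{(N-1)\cdots(N-j)}\le\frac1{j!}\Bigl(\frac z{N-1}\Bigr)^j .
\]
For $j>z$ the probability is zero. The expected number of resolved pairs at rank distance at most $z$
is thus at most $Ne^{dz/(N-1)}\le Nn^{1/4}$. There are at least $Nz/2$ pairs at such a distance, and
$z=\Omega(\sqrt n)$. For large $n$, some ranking therefore leaves at least
$Nz/4=\Omega(\min\{n^2,n^3\log n/M\})$ pairs unresolved.

\subsubsection{Converse for $n^{3/2}\le M\le c_0n^2$}
Take three disjoint sets of $\ell=\lfloor n/3\rfloor$ keys, and put
\[
\rho=M/\ell^2,\qquad d=M/\ell,\qquad\lambda=\tfrac14\log_2n,\qquad
s=\lfloor\lambda/(1024\rho)\rfloor .
\]
If $c_0$ is small enough then $s\ge5\lambda$. Also $s=O(\sqrt n\log n)$, so \eqref{eq:hole} holds for
large $n$. Give each triple from Lemma~\ref{lem:hole} a range of $3s$ consecutive ranks, with $A_1$
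first, then $A_2$, then $A_3$. Moving $A_2$ in front of $A_1$ in every triple changes no outcome, and
it reverses at least $s^2\cdot\ell/(4s)=\Omega(n^3\log n/M)$ pairs. All these pairs are unresolved. Any
estimate of the ranking misorders at least half of them for one of the two rankings, which also proves
the claim in Remark~\ref{rem:kt}. \hfill\IEEEQED

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

Write $\gamma_k=1/k$ for sorting and $\gamma_k=1/(2^k-1)$ for selection. In both cases the claimed
order is
\[
F_k(n)=n^{1+\gamma_k}(\ln n)^{1-\gamma_k}.
\]

\subsubsection{Achievability}
We use induction on $k$. For $k=1$, comparing all pairs costs $O(F_1(n))=O(n^2)$. For $k\ge2$ take
$\Delta=\lceil n^{1-\gamma_k}(\ln n)^{\gamma_k}\rceil\le n$. The first terms of \eqref{eq:recsort} and
\eqref{eq:recsel} are then $O(F_k(n))$. The second term of \eqref{eq:recsort} is
\[
O\bigl(n\,\Delta^{1/(k-1)}(\ln n)^{(k-2)/(k-1)}\bigr)=O\bigl(n^{1+1/k}(\ln n)^{1-1/k}\bigr).
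\]
For selection we have $(1-\gamma_k)(1+\gamma_{k-1})=1+\gamma_k$, and hence also
$\gamma_k(1+\gamma_{k-1})+1-\gamma_{k-1}=1-\gamma_k$. So the second term of \eqref{eq:recsel} is
\[
O\bigl(\Delta^{1+\gamma_{k-1}}(\ln n)^{1-\gamma_{k-1}}\bigr)=O(F_k(n)).
\]

\subsubsection{States of the adversary}
The adversary maintains a partial order that contains all its answers so far. Every linear extension of
this order is a ranking consistent with those answers.

\begin{definition}[Cluster, state]
A \emph{cluster} of type $(t,\ell)$ consists of three \emph{stacks}. Each stack consists of $t$
\emph{layers} of $\ell$ keys, numbered $1,\dots,t$. One key of the cluster is below another exactly
when they are in the same stack and its layer has a smaller number. We write $w=t\ell$ for the size of
a stack.

A \emph{state} is a partial order obtained by arranging single keys, and $K$ clusters of one type, in a
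line. Every key is below all keys of the later members of the line. The state is \emph{centered} if
$K=1$ and the median rank is the $(2\lceil t/2\rceil\ell)$-th of the ranks occupied by the cluster.
\end{definition}

\begin{lemma}[One round]\label{lem:round}
Consider a state with $K$ clusters of type $(t,\ell)$ and a round of at most $M$ comparisons. For
$\lambda\ge1$ put
\[
\rho=\frac{16M}{Kw^2},\qquad d=\frac{8M}{Kw},\qquad
s=\Bigl\lfloor\frac\lambda{1024\rho}\Bigr\rfloor,\qquad
t'=\Bigl\lceil\frac{1152\cdot2^\lambda ds}{\ell}\Bigr\rceil .
\]
Then $t'\le\lceil2^\lambda\lambda t\rceil$. Suppose that
\begin{equation}\label{eq:cond}
d\ge1,\qquad\max\{5\lambda,2t'\}\le s\le2^{-\lambda}\ell/128 .
\end{equation}
Then the adversary can pass to a state that extends the old one, decides every comparison of the round,
and has $K'$ clusters of type $(t',\ell')$ with $s/4\le w'=t'\ell'\le s/2$. Moreover, it can do so in
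either of the following ways:
\begin{enumerate}
\item[(a)] with $K'w'\ge Kw/64$;
\item[(b)] with the new state centered, provided the old state is centered.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
The bound on $t'$ follows from $ds/\ell\le\lambda t/2048$. Put $\tau=\lceil t/2\rceil$ and
$\ell'=\lfloor s/(2t')\rfloor$, so that $s/4\le t'\ell'\le s/2$.

A \emph{group} is a choice of one layer from each stack of a cluster. Its $3\ell$ keys are pairwise
incomparable in the old state. Call a group \emph{sparse} if the round has at most $\rho\ell^2$ cross
edges and at most $d\ell$ inner edges on its three layers. In a sparse group, Lemma~\ref{lem:hole}
provides at least $\ell/(4s)$ disjoint triples of $t'$-colorable sets of size $s$.

Each such triple contains a cluster of type $(t',\ell')$. To see this, cut the color classes of each
set into pieces of size $\ell'$. Fewer than $t'\ell'\le s/2$ keys are left over, so there are at least
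$t'$ pieces. Take $t'$ of them as the layers of a stack. No comparison of the round joins two stacks or
lies inside a layer. Consequently any state whose clusters arise in this way decides the whole round.

(a) For each cluster choose $\alpha_1,\alpha_2,\alpha_3$ independently and uniformly in $[0:\tau-1]$.
Form the $\tau$ groups with layer numbers $(\alpha_1+j,\alpha_2+j,\alpha_3+j)$, $j\in[1:\tau]$. These
numbers are at most $2\tau-1\le t$. An edge between two stacks lies in one of the groups with
probability at most $1/\tau$. So we can fix the shifts so that the $K\tau$ groups have at most $M/\tau$
cross edges in total. They have at most $M$ inner edges in total. Since
\[
\frac{4M}{K\tau^2}\le\rho\ell^2,\qquad\frac{4M}{K\tau}\le d\ell,
\]
at least half of the groups are sparse.

Inside each old cluster, place first the layers that precede the groups, then the groups in order of
$j$, and then the remaining layers. Inside each sparse group, arrange its new clusters and its leftover
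keys in any line. Order all other keys as single keys, consistently with the old state. The result
extends the old state, and
\[
K'w'\ge\frac{K\tau}2\cdot\frac{\ell}{4s}\cdot\frac s4\ge\frac{Kw}{64}.
\]

(b) Choose $j_1,j_2$ independently and uniformly in $[1:\tau]$, and put $j_3=2\tau+1-j_1-j_2\in[1:t]$.
Any two of these numbers determine the third. So the group $(j_1,j_2,j_3)$ contains a given edge
between two stacks with probability at most $1/\tau^2$. It contains a given edge inside a layer with
probability at most $1/\tau$. By Markov's inequality, some choice gives a sparse group.

Place the $j_1+j_2+j_3-3=2\tau-2$ layers that precede this group below it, and the remaining layers
above it, as single keys. The median is now the $2\ell$-th key of the group. Take one new cluster in
the group. It has $3w'\le\ell$ keys, so at least $2\ell$ keys of the group are left. Put
$R'=2\lceil t'/2\rceil\ell'\le3w'$. Place $2\ell-R'$ of the leftover keys below the new cluster and the
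others above it. The new state is centered.
\end{IEEEproof}

\begin{lemma}[Last round]\label{lem:last}
Consider a state with $K$ clusters of stack size $w$, and a final round of at most $M$ comparisons. If
$M<Kw^2$, the adversary can leave the ranking undetermined. If the state is centered and $M<w^2/4$, it
can leave the median undetermined.
\end{lemma}

\begin{IEEEproof}
The state has at least $Kw^2$ incomparable pairs, so in the first case one of them, $\{x,y\}$, is not
compared. Some linear extension gives $x$ and $y$ consecutive ranks: list first all keys that are below
$x$ or below $y$, then $x$ and $y$, and then the rest. Exchanging $x$ and $y$ gives another linear
extension with the same outcomes.

In the second case, choose a random group as in part (b) of the preceding proof. Its expected number of
cross edges is at most $M/\tau^2<\ell^2$. So some such group contains two keys that are not compared.
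Place the group as before, and give these two keys the positions $2\ell$ and $2\ell+1$ in it.
Exchanging them changes the median but no outcome.
\end{IEEEproof}

\subsubsection{Converse}
Write $\gamma=\gamma_k$. Suppose an algorithm makes at most $M=\varepsilon F_k(n)$ comparisons in each
round, where $0<\varepsilon<1$. Put
\[
\beta=\frac{n\ln n}M=\frac1\varepsilon\Bigl(\frac{\ln n}n\Bigr)^{\gamma},\qquad
\eta=\frac\gamma{4k},\qquad\lambda=\eta\log_2n .
\]
Below, the implied constants depend only on $k$, and $n$ is large in terms of $k$ and $\varepsilon$.

Start from one cluster of type $(1,\ell_0)$, where $\ell_0=\lfloor n/6\rfloor$. Place
$\lceil n/2\rceil-2\ell_0$ single keys below it and the rest above it. This state is centered. In each
of the first $k-1$ rounds apply Lemma~\ref{lem:round}, using (a) for sorting and (b) for the median. We
claim that after $i\le k-1$ rounds $t_i\le n^{2\eta i}$, and
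\begin{align}
K_iw_i&=\Theta(n), & w_i&=\Theta(n\beta^{\,i}) &&\text{for sorting,}\label{eq:invsort}\\
K_i&=1, & w_i&=\Theta(n\beta^{\,2^i-1}) &&\text{for the median.}\label{eq:invsel}
\end{align}

The claim holds for $i=0$. Assume it for some $i\le k-2$. The parameter $s$ of Lemma~\ref{lem:round}
is the integer part of a quantity of order
\[
\frac{K_iw_i^2\ln n}{M}=\beta w_i\cdot\frac{K_iw_i}{n}.
\]
This is of order $n\beta^{\,i+1}$ for sorting and $n\beta^{\,2^{i+1}-1}$ for the median. We now check
\eqref{eq:cond}.
\begin{itemize}
\item Since $K_iw_i\le n\le M$, we have $d\ge1$.
\item Since $i+1\le k-1$, the orders just found give $s\ge n^\gamma$ in both cases. Also
$t'\le\lceil n^\eta\lambda t_i\rceil\le n^{2\eta(i+1)}\le n^{\gamma/2}$. Hence
$s\ge\max\{5\lambda,2t'\}$.
\item We have $s/\ell_i=O(\beta t_i)=O(\beta n^{\gamma/2})$. This is $o(n^{-\eta})=o(2^{-\lambda})$,
because $\eta<\gamma/2$.
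\end{itemize}
So the lemma applies. It gives $w_{i+1}=\Theta(s)$ and $t_{i+1}=t'$, and for sorting
$K_{i+1}w_{i+1}\ge K_iw_i/64$. This proves the claim for $i+1$.

After $k-1$ rounds, \eqref{eq:invsort} gives for sorting
\[
K_{k-1}w_{k-1}^2=\Theta(n^2\beta^{\,k-1})=\Theta\bigl(\varepsilon^{-(k-1)}F_k(n)\bigr).
\]
For the median, \eqref{eq:invsel} and the identity $(2^k-2)\gamma=1-\gamma$ give
\[
w_{k-1}^2=\Theta(n^2\beta^{\,2^k-2})=\Theta\bigl(\varepsilon^{-(2^k-2)}F_k(n)\bigr).
\]
If $\varepsilon$ is small enough in terms of $k$, each of these quantities exceeds $4M$, and the
algorithm fails by Lemma~\ref{lem:last}. Thus $\Sort_k(n)$ and $\Sel_k(n,\lceil n/2\rceil)$ are
$\Omega(F_k(n))$ for their respective values of $\gamma_k$. Since
$\Sel_k(n)\ge\Sel_k(n,\lceil n/2\rceil)$, the proof is complete. \hfill\IEEEQED

\end{document}
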